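\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\scn}{\mathrm{sc}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Frob}{Frob}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
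\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Adelic Images of Regular Polarizable Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a totally real or CM field $K$ with absolute Galois group $\Gal_K$. Let $\cR=\{r_\lambda\}$ be a weakly compatible system of semisimple representations of $\Gal_K$ with coefficients in a number field $M$ \cite[\S5.1]{BLGGT}. Call $\cR$ \emph{admissible} if it is a finite direct sum of systems, each of which is pure, regular (has distinct Hodge--Tate weights) and totally odd polarizable. The systems attached to regular algebraic polarizable cuspidal representations of $\GL_n$ are admissible. So is the semisimplified $i$th cohomology of a smooth projective variety over a totally real field whose Hodge numbers in degree $i$ are at most $1$. After enlarging $M$, each $r_\lambda$ is defined over $M_\lambda$, and we view $\rho_\ell=\bigoplus_{\lambda\mid\ell}r_\lambda$ as a representation over $\Q_\ell$. Let $\Gamma_\ell$ be its image and $\bG_\ell$ the Zariski closure of $\Gamma_\ell$.

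Serre's open image theorem for elliptic curves \cite{Se1}, and its analogue for modular forms \cite{Ri}, suggest two general conjectures. The first, due to Serre \cite{Se2}, is that the identity components $\bG_\ell^\circ$ all come from one group over $\Q$. For the second, let $\bG_\ell^{\scn}$ be the simply connected cover of the quotient of $\bG_\ell^\circ$ by its radical. Let $\Gamma_\ell^{\scn}\subset\bG_\ell^{\scn}(\Q_\ell)$ be the preimage of the image of $\Gamma_\ell\cap\bG_\ell^\circ(\Q_\ell)$ in that quotient. Larsen \cite{La} proved that $\Gamma_\ell^{\scn}$ is a hyperspecial maximal compact subgroup for a set of primes of density $1$, and conjectured that only finitely many primes are exceptional.

Hui and Larsen proved the second conjecture when $\bG_\ell$ is of type A \cite{HL1}, and for abelian varieties and the second cohomology of hyperk\"ahler varieties \cite{HL2}. For its analogue in positive characteristic see \cite{CHTa}. The difficulty outside type A is that the image mod $\ell$ might lie in a proper semisimple subgroup of full rank, such as $\mathrm{SL}_2\times\mathrm{SL}_2\subset\mathrm{Sp}_4$. For automorphic systems this is tied to the question of irreducibility. Earlier results there cover sets of primes of positive density or of density $1$ \cite{BLGGT,PT,PSW,FW}, or small dimensions, where Serre's modularity conjecture is available over $\Q$ \cite{Hu2}. See also \cite{Da} for type $G_2$.

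We prove both conjectures for admissible systems at all but finitely many primes, with no restriction on the dimension or the type.

\begin{thm}\label{main}
Let $\cR$ be admissible. There is a connected reductive group $\bG$ over $\Q$ such that for all sufficiently large $\ell$:
\begin{enumerate}
\item[(i)] $\bG_\ell^\circ\cong\bG\times_\Q\Q_\ell$;
\item[(ii)] $\Gamma_\ell^{\scn}$ is a hyperspecial maximal compact subgroup of $\bG_\ell^{\scn}(\Q_\ell)$.
\end{enumerate}
\end{thm}

Section 3 deduces an adelic open image theorem, and a common generalization of (ii) and the type A theorem which applies to arbitrary varieties.

The starting point is that a fixed automorphic form has no congruences modulo a large prime. Its patched Taylor--Wiles Hecke algebra is therefore a power series ring, and we study the locus in it where the Galois representation becomes reducible. Poincar\'e duality on a Shimura variety shows that this locus has no divisorial component. This rules out conjugate self-dual constituents mod $\ell$. Other constituents can occur for a priori consistent reasons, for instance through $\mathrm{SL}_3\subset G_2$. To rule them out we fill the gaps between the Hodge--Tate weights with Hecke characters. Each character gives an inequality between weights, and the sum of these inequalities contradicts purity.

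Several tools are borrowed: patching with ultrafilters \cite{Sc,Pan}, patched Galois cohomology \cite{Sw}, generalized matrix algebras \cite{BC1}, Taylor--Wiles primes without residual hypotheses \cite{NT}, level raising through the pairing on old forms (going back to Ribet, cf.\ \cite{BG}), and Taylor's substitute for Ihara's lemma \cite{Ta}. The mod $\ell$ purity statement in Proposition~\ref{shimura} is an instance of a conjecture of Ito \cite{It}.

\section{The Main Theorem}

Frobenius elements are geometric, the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\bar r$ denotes the semisimplified reduction of $r$. The letter $F$ denotes an imaginary CM field. We put $d=[F^+:\Q]$ and fix a complex conjugation $c\in\Gal_{F^+}$.

A \emph{cuspidal system} is the system attached to a regular algebraic, conjugate self-dual, cuspidal representation $\pi$ of $\GL_n(\A_F)$. Its members $r$ are pure of weight $n-1$ and satisfy local-global compatibility, and $r^c\cong r^\vee\otimes\epsilon^{1-n}$ through a symmetric form \cite{BLGGT,BC2,Ca}. Thus $\ad r$ extends to $\Gal_{F^+}$, with $c$ acting as minus the adjoint. The system is \emph{connected} if the algebraic monodromy group of $\ad r|_{\Gal_F}$ is connected. This does not depend on $\lambda$. We use the following theorems.
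\begin{enumerate}
\item[(A)] \cite{PT} A pure, regular, totally odd polarizable system becomes a sum of twists of cuspidal systems over a CM extension, which may be taken linearly disjoint from any given finite extension. A cuspidal system is irreducible at all $\lambda$ above a set of primes of positive density.
\item[(B)] \cite[Theorem 5.5.1]{BLGGT} Let $r$ be regular, totally odd polarized and potentially diagonalizable, of dimension $n$. If $\ell\ge2(n+1)$, $\zeta_\ell\notin F$ and $\bar r|_{\Gal_{F(\zeta_\ell)}}$ is irreducible, then $r$ belongs to a pure compatible system.
\item[(C)] \cite{Th} If $r$ belongs to a cuspidal system and is irreducible on $\Gal_\infty:=\Gal_{F(\zeta_{\ell^\infty})}$, then $H^1_f(F^+,\ad r)=0$.
\end{enumerate}

\begin{lem}\label{odd}
Let $r$ be an irreducible member of a cuspidal system, with $\ell$ large. For every direct summand $\mathfrak a$ of the $\Gal_{F^+}$-module $\ad r$, the sum $\sum_{v\mid\infty}\dim\mathfrak a^{c_v}$ equals the total number of negative Hodge--Tate weights of $\mathfrak a$. In particular, each complex conjugation acts on the Lie algebra of the monodromy group as a Chevalley involution.
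\end{lem}

\begin{proof}
A self-twist of $r$ factors through the component group of its monodromy, which is independent of $\lambda$. So (C) applies for large $\ell$. By the Euler characteristic formula, the number of negative weights of $\mathfrak a$ is at most $\sum\dim\mathfrak a^{c_v}$. The same holds for a complement of $\mathfrak a$, and equality holds for $\ad r$. Finally, the fixed space of an involution of a reductive Lie algebra has dimension at least the number of positive roots, with equality only for Chevalley involutions.
\end{proof}

\begin{lem}\label{reduce}
Over a finite CM extension, every admissible system is a direct sum of twists of connected cuspidal systems by algebraic Hecke characters.
\end{lem}

\begin{proof}
Pass to an imaginary CM field and twist the summands so that their sum is pure, regular and polarized. Let $K^{\mathrm{conn}}$ be the field over which its monodromy becomes connected. Apply (A) over the largest CM subfield of $K^{\mathrm{conn}}$, avoiding $K^{\mathrm{conn}}$. We obtain a field $F$ with no proper CM extension inside $FK^{\mathrm{conn}}$.

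Let $r$ be an irreducible member, with $\ell$ large, of one of the cuspidal summands. By Lemma~\ref{odd}, a product of two complex conjugations acts on the Lie algebra of the monodromy group by an inner automorphism. So the subgroup of $\Gal_F$ acting by inner automorphisms has a CM fixed field, and is all of $\Gal_F$. The centralizer of the identity component is commutative by regularity. It is therefore central, hence scalar, and $\ad r$ has connected monodromy.
\end{proof}

Most of this section is devoted to the following step.

\begin{thm}\label{irred}
If $\{r_\lambda\}$ is a connected cuspidal system, then $\bar r_\lambda$ is absolutely irreducible for all but finitely many $\lambda$.
\end{thm}

We may assume $n$ is even. Otherwise, tensor with the system of a level one eigenform of large weight and apply Lemma~\ref{reduce}. By solvable base change we may also assume the following.
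\begin{itemize}
\item $F$ contains an imaginary quadratic field $E_0$, and every place of $F^+$ above a prime ramified in $F$ splits in $F$.
\item $\pi$ is Iwahori-spherical, and unramified outside the set $\Sigma$ of places of $F^+$ above some nonempty finite set of primes split in $E_0$.
\item $d>(n+1)^2(|\Sigma|+3)$.
\item $\pi$ is a base change from a CM subfield $F_1\supset E_0$ of index $2$, and the generator $\gamma$ of $\Gal(F/F_1)$ moves every place of $\Sigma$.
\end{itemize}
The first two conditions are standard. For the last two, take a cyclic extension of large degree in which $\Sigma$ is inert, then a quadratic one in which it splits, both with conductor split in $E_0$.

Let $H_\tau$ be the set of Hodge--Tate weights at an embedding $\tau$ of $F$. Choose an interval of integers $I$, symmetric about $(n-1)/2$, which strictly contains every $H_\tau$. Enumerate $I\setminus H_\tau=\{t_{\tau,1},t_{\tau,2},\dots\}$ so that $t_{\tau c,i}=n-1-t_{\tau,i}$ and $t_{\tau\gamma,i}=t_{\tau,i}$. Choose algebraic Hecke characters $\theta_i$ with weights $t_{\tau,i}$ and $\theta_i\theta_i^c=\epsilon^{1-n}$, ramified exactly at the places above $\Sigma$. From now on $\ell$ is large with respect to all these data, and $r=r_\lambda$. An element $g$ is \emph{regular} if the eigenvalues of $\bar r(g)$ are distinct and differ from every $\bar\theta_i(g)$.

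\begin{lem}\label{envelope}
Put $\bar r_{\mathrm{tot}}=\bar r\oplus\bigoplus_i\bar\theta_i$.
\begin{enumerate}
\item[(i)] Some $z\in\Gal_F$ has $\bar r_{\mathrm{tot}}(z)$ scalar and $\bar\epsilon(z)\ne1$.
\item[(ii)] The proportion of regular elements in $\bar r_{\mathrm{tot}}(\Gal_\infty)$ tends to $1$ as $\ell\to\infty$.
\item[(iii)] The constituents of $\bar r$ stay irreducible on subgroups of $\Gal_\infty$ of bounded index. The trace of any nonempty sum of them is nonzero on a proportion of $\bar r(\Gal_F)$ tending to $1$.
\item[(iv)] If a constituent has Fontaine--Laffaille weights $J_\tau\subset H_\tau$, then $\sum_\tau\sum_{u\in J_\tau}(2u-n+1)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply the theory of algebraic envelopes \cite{Hu1}, \cite[\S\S2--3]{Hu2} to the $\Q$-rational system underlying $r\oplus\bigoplus\theta_i\oplus\epsilon$. It gives a connected reductive group $\underline G$ over $\F_\ell$, acting semisimply, whose derived group is Nori's group. Its formal bi-character is that of the $\ell$-adic monodromy group. The residual image of a fixed open subgroup of $\Gal_F$ has bounded index in $\underline G(\F_\ell)$. By \cite{DH}, applied to $\ad r$, the projective image of $\bar r$ lies in that of $\underline G$.

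By purity, $\underline G$ contains the central cocharacter acting by $t^{n-1}$ on $\bar r_{\mathrm{tot}}$ and by $t^{-2}$ on $\bar\epsilon$. This gives (i), and shows that modulo scalars the image of $\Gal_\infty$ has bounded index. The groups $\underline G$ form a bounded family. By regularity their weights on $\bar r$ are distinct and differ from those on the $\bar\theta_i$. So (ii) and (iii) follow from the Lang--Weil estimates.

For (iv), fix an unramified prime $p$. The determinant of the constituent $\sigma$ is unramified outside $\ell$. By class field theory, $\prod_{w\mid p}\det\sigma(\Frob_w)\equiv p^{\sum_\tau\sum u}$. Both sides are reductions of algebraic numbers from a fixed finite set, so for large $\ell$ these numbers are equal. Now compare absolute values.
\end{proof}

\subsection*{Families and their cohomology}
Let $\cO$ be a large enough finite extension of the integers of $M_\lambda$, with $\zeta_\ell\in\cO$, uniformizer $\varpi$ and residue field $k$. Fix a place $q_0=w_0w_0^c\notin\Sigma$ of $F^+$ that splits completely in the field cut out by $\bar r_{\mathrm{tot}}\oplus\bar\epsilon$. Let $N_0\equiv1\pmod\ell$ be its norm, and let $\phi,\iota_0$ be a Frobenius and a tame inertia generator at $w_0$. Put $\Sigma'=\Sigma\cup\{q_0\}$. Consider the maximal pro-$\ell$ extension of that field unramified outside $\Sigma'$ and $\ell$. Let $F^\dagger$ be the finite subextension fixed by term $2n+2$ of the lower $\ell$-central series.

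A \emph{Taylor--Wiles datum} $q$ is a regular element of the image of $\Gal_\infty$ in $\Gal(F^\dagger/F)$, together with an eigenvalue of it on $\bar r_{\mathrm{tot}}$. We use \emph{all} data, each repeated four times. For each $q$ and $N\ge1$ choose a degree one place $w_{q,N}$ of $F$ with this Frobenius and with norm $\equiv1\pmod{\ell^N}$. For fixed $N$ the residue characteristics are to be distinct and new. Let $Q$, resp.\ $Q_\theta$, be the set of data whose eigenvalue belongs to $\bar r$, resp.\ to $\bar\theta$, for $\theta$ one of the $\theta_i$.

We work either with $\bar r$ and $Q$, or with $\bar r\oplus\bar\theta$ and $Q\cup Q_\theta$. Let $m$ be the number of data in use, and $S=\cO[[s_q]]$ the power series ring in $m$ variables. Fix a nonprincipal ultrafilter on the set of $N$, and put $\Omega=\prod_N\Gal_F$.

A \emph{family} consists of a finite local $S$-algebra $T$ with residue field $k$, a finite $T$-algebra $E$ spanned by the image of a homomorphism $\Omega\to E^\times$, and a $T$-linear anti-involution $*$ of $E$. We require the following.
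\begin{enumerate}
\item[(a)] $E$ is a generalized matrix algebra. That is, $1$ is a sum of orthogonal idempotents $e_i$ with $e_iEe_i=Te_i\cong T$, and $\tr x=\sum e_ixe_i$ is a trace. It lifts the trace of $\bar r$ (or $\bar r\oplus\bar\theta$), and its values generate $T$ over $S$.
\item[(b)] $g^*=\epsilon(g)^{1-n}cg^{-1}c$ for $g\in\Omega$.
\item[(c)] In each finite quotient of $E$, the map from $\Omega$ is an ultralimit of homomorphisms from $\Gal_F$. These are Fontaine--Laffaille at $\ell$ with weights in $I$, and unramified outside $\Sigma'$, $\ell$, the $w_{q,N}$ and their conjugates. At $w_{q,N}$, a fixed tame generator $\iota_q$ acts as $1+s_qe_q$, where $e_q$ is the spectral idempotent of Frobenius for the chosen eigenvalue.
\end{enumerate}

Patching the Hecke algebras of a unitary group in the usual way \cite{Sc,Pan} gives a family over each quotient domain of the support of the patched module. At finite level, $E$ is the algebra spanned by $\Gal_F$ in the product of the classical representations. Property (a) is \cite[Theorem 1.4.4]{BC1}, since the residual representation is multiplicity free, and (c) is local-global compatibility \cite[\S3]{CHT}. The radical of $\bar E:=E\otimes_Tk$ has vanishing $(n+1)$st power. So $\Omega$ acts on $\bar E$ through $\Gal(F^\dagger/F)$, and the number of generators of $E$ is bounded independently of $N$.

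For a prime $x$ of $T$ with residue field $\kappa$, the semisimple quotient of $E\otimes\kappa$ is $\fh_x=\prod_a\End(\sigma_a)$. We call the $\sigma_a$ the \emph{constituents} at $x$. They are permuted by $*$, and those fixed by $*$ are \emph{self-dual}. Put
\[
\codim x=m-\dim T/(x,\varpi),\qquad \fm_{ab}=\Hom(\sigma_a,\sigma_b)\oplus\Hom(\sigma_b,\sigma_a).
\]

\begin{lem}\label{normal}
Let $E$ be a generalized matrix algebra over a complete local ring, spanned by a group. A normal subgroup that spans $E$ modulo its radical spans $E$.
\end{lem}

\begin{proof}
Let $E_1$ be the span of the subgroup. We may take the $e_i$ in $E_1$. For $g$ in the group choose $u\in E_1^\times$ congruent to $g$ modulo the radical. Conjugation by $u^{-1}g$ takes the $e_i$ to idempotents of $E_1$ with the same reductions, so after changing $u$ it fixes them. Then $u^{-1}g$ is diagonal, and so lies in $E_1$.
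\end{proof}

Let $V$ be a finitely generated $E$-bimodule, central over $T$, with a compatible involution $*$. Let $\Omega$ act by conjugation and $c$ by $-*$. If $V$ is finite, it is a $\Gal_{F^+}$-module for almost all $N$. Form its Selmer complex, with ramification allowed as in (c). The local complex at $\ell$ is $[V\to Z^1_f]$. At $q$ it is $[V\to Z^1_q]$, where $Z^1_q$ consists of the cocycles whose component in $(1-e_q)V(1-e_q)$ vanishes on inertia. Both are exact in $V$. Take the ultraproduct over $N$, and for general $V$ the inverse limit over finite quotients. This gives an exact $T$-linear functor to complexes with finitely generated cohomology. There are three versions:
\begin{itemize}
\item $H^i_c$, with the zero local complex at $\Sigma'$;
\item $\tilde H^i$, with no condition at $\Sigma'$;
\item $H^i$, for $V$ unramified at $q_0$, with no condition at $\Sigma$ and the unramified condition at $q_0$.
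\end{itemize}
By localization they are also defined for bimodules over $E\otimes\kappa$. We write $h^i$ and $\tilde h^i$ for dimensions. By Poitou--Tate duality and Lemma~\ref{envelope}(i), all three vanish in degrees $\ge3$. For $H$, and likewise for $\tilde H$,
\begin{equation}\label{euler}
\chi(V):=h^1-h^0-h^2=\sum_q\dim e_qVe_q+\mathrm{neg}(V)-\sum_{v\mid\infty}\dim V^{c_v}.
\end{equation}
Here $\mathrm{neg}(V)$ counts negative Fontaine--Laffaille weights over all embeddings of $F^+$. For finite $V$ this is the Greenberg--Wiles formula, and $\mathrm{neg}$ is a linear function of the lengths of the $e_iVe_j$. The formula over $\kappa$ follows by applying it to the Koszul homology of a system of parameters of $T/x$.

A class $y\in\tilde H^1(V)$ has \emph{residues} $e_qy(\iota_q)e_q$. A continuous $\cO$-linear derivation $\delta\colon E\to V$, averaged so as to commute with $*$, gives the cocycle $g\mapsto\delta(g)g^{-1}$. This satisfies the local conditions. At $\ell$ the reason is that $E\oplus V$, with the action twisted by $\delta$, is again an $E$-module. In particular, a derivation $\partial\colon T/x\to\kappa$, applied to matrix entries, gives a class in $\tilde H^1(\fh_x)$ with residues $\partial s_q/(1+s_q)$. If the class vanishes then $\partial$ kills all traces, so $\partial=0$. These classes therefore form a space $D_x$ with
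\[
\dim D_x\ge m-\codim x .
\]

\begin{prop}\label{unobs}
For every family, $H^2_c(E)=0$. Hence $H^2_c$ vanishes on every quotient of $E$.
\end{prop}

\begin{proof}
As $H^2_c$ is right exact, it suffices to treat $\bar E$. We first show that the regular elements of $\Gal_\infty$ span $\bar E$. By Lemmas~\ref{envelope} and~\ref{normal}, $\Gal_\infty$ spans it. Let $P\subset\bar E^\times$ be the image of the kernel of $\bar r_{\mathrm{tot}}|_{\Gal_\infty}$; it is an $\ell$-group. Small representations of finite groups with no normal $\ell$-subgroup are semisimple \cite{Gu}, so $\bar E/(P-1)\bar E$ is semisimple. A nonzero matrix coefficient of a representation of dimension at most $n+1$ is nonzero on at least $1/(n+1)^2$ of the group. So by Lemma~\ref{envelope}(ii) the regular elements span this quotient. Their span is stable under $P$, and Nakayama's lemma proves the claim.

The dual of $H^2_c(\bar E)$ consists of classes $y$ with values in $\bar E^\vee(1)$ that are unramified at each $q$ and satisfy $\langle y(\Frob_q),e_q\rangle=0$. On $\Gal_F$ such a class factors through $\Gal(F^\dagger/F)$. Since we use all data, $\langle y(g),g\rangle=0$ for every regular $g\in\Gal_\infty$.

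Let $h\in\Gal_\infty$ be trivial in $\bar E^\times$ and under $\bar r_{\mathrm{tot}}$. Comparing $g$ with $hg$ gives $\langle y(h),g\rangle=0$ for all regular $g$, so $y(h)=0$. Thus $y$ is inflated from the quotient of $\Gal_F$ by these $h$. A suitable $\ell$-power of the element $z$ of Lemma~\ref{envelope}(i) is central in that quotient and acts on $\bar E^\vee(1)$ by a scalar other than $1$. Hence $y=0$.
\end{proof}

Call $x$ \emph{good} if $\codim x\le3$, $\fh_x$ is unramified at $q_0$, and $H^2(F_w,\End(\bigoplus\sigma_a))=0$ for all $w$ above $\Sigma$. For such $x$ let $\nu$ be the number of classes of eigenvalues of $\phi$ modulo $N_0^\Z$, and put $\delta(x)=\dim\fh_x^{\phi}-\nu\ge0$.

\begin{prop}\label{dim}
Let $x$ be a prime of a family with $\codim x\le3$.
\begin{enumerate}
\item[(i)] All constituents at $x$ are self-dual, and $*$ is of orthogonal type on each. Hence $\chi(\fh_x)=m$ and $\chi(\fm_{ab})=0$.
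\item[(ii)] Let $R$ be the radical of $E\otimes\kappa$. Then $R/R^2$ is a sum of copies of the $\fm_{ab}$, which we call \emph{edges}. The copies of $\fm_{ab}$ give linearly independent classes in $\tilde H^1(\fm_{ab})$, and these lie in $H^1$ if $\iota_0=1$ in $E\otimes\kappa$.
\item[(iii)] If $x$ is good, then $\codim x\ge\delta(x)+\sum_{a<b}h^1(\fm_{ab})^2$.
\item[(iv)] If $x$ is good, then for each $a<b$,
\[
\codim x\ge\delta(x)+\tilde h^1(\fm_{ab})\bigl(\tilde h^1(\fm_{ab})-\dim H^2(F_{w_0},\fm_{ab})\bigr).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $\fh=\fh_x$. The type of $*$ on a self-dual constituent is the same for all complex conjugations. So if (i) fails, \eqref{euler} gives $\chi(\fh)\le m-d$. Now $h^0\le n+1$, and $\tilde h^2\le(n+1)^2|\Sigma'|$ by Proposition~\ref{unobs}. This contradicts $\dim D_x\ge m-3$.

For (ii), a bimodule map $R/R^2\to\fm_{ab}$ extends to a derivation of $E\otimes\kappa$ vanishing on a Levi subalgebra. This derivation is inner only if it is zero (cf.\ \cite[Theorem 1.5.5]{BC1}).

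For (iii), Proposition~\ref{unobs} gives $H^2(\fh)=0$, so $h^1(\fh)=m$. It also shows that
\[
H^1(\fh)\to H^1_{\mathrm{ur}}(F_{w_0},\fh)
\]
is surjective. Its kernel $V_0$ has dimension $m-\dim\fh^\phi$. Putting $\phi$ in Jordan form shows that the image of a class in $D_x$ depends only on the derivatives of the eigenvalues of $\phi$. So $D_x$ has image of dimension at most $\nu$. Consequently $D_x\cap V_0$ has codimension at most $\codim x-\delta(x)$ in $V_0$.

Let $R'=\bigoplus\fm_{ab}\otimes H^1(\fm_{ab})^\vee$. The tautological cocycle defines a homomorphism from $\Omega$ to the units of the square-zero extension $E'=\fh\ltimes R'$. Its image spans $E'$, because the classes are independent, and its $T/x$-span is a family. So $H^2_c(E')=0$, and $H^1_c(\fh)\to H^2_c(R')$ is onto. Therefore the connecting map $V_0\to H^2(R')$ is onto. It kills $D_x\cap V_0$, since every derivation of $\kappa$ extends entrywise to $E'$. As $h^2(\fm_{ab})=h^1(\fm_{ab})$, this proves (iii).

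For (iv), argue in the same way with $R'=\fm_{ab}\otimes\tilde H^1(\fm_{ab})^\vee$. The image of $H^2_c(\fm_{ab})$ in $\tilde H^2(\fm_{ab})$ has codimension $\dim H^2(F_{w_0},\fm_{ab})$.
\end{proof}

\subsection*{The family of $\pi$}
In this subsection $S$ has the variables $q\in Q$.

\begin{prop}\label{shimura}
There is a family $E$ with $T=S$, unramified at $q_0$, whose trace specializes to $\tr r$ when all $s_q$ are $0$. There is also a finite free $S$-module $H$ with an action of $\Omega$ such that:
\begin{enumerate}
\item[(i)] $\tr_H(g)=\tr(g)\tr(g^\gamma)$, where $g^\gamma$ is the conjugate of $g$ by a fixed lift of $\gamma$;
\item[(ii)] $H$ has a perfect pairing with $\langle gy,cgc\,y'\rangle=\epsilon(g)^{2-2n}\langle y,y'\rangle$;
\item[(iii)] $H^2(F_w,\End H)=0$ for all $w$ above $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G/\Q$ be the unitary similitude group of \cite[\S2.1]{Ca}. It is quasi-split at all finite places, has signature $(1,n-1)$ at two real places exchanged by $\gamma$, and is definite at the others. Its Shimura varieties $X_U$ are projective of dimension $2n-2$ over $F_1$. We use levels on which the similitude character $\mathrm{sim}$ has image $\hat\Z^\times$, so that $X_U(\mathbb C)$ is a locally symmetric space for the unitary group. At a level that is not neat we take invariants from a fixed neat normal subgroup.

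Every eigensystem in the cohomology has a base change $\Pi$, an isobaric sum of conjugate self-dual discrete representations \cite[Corollary 5.3]{Lab}. A cuspidal $\Pi$ occurs in the middle degree with multiplicity $n^2\dim\Pi_f^U$ \cite[Theorems 5.4, 5.9]{Lab}. With suitable normalizations, the semisimplified Galois action on this part is a multiple of a twist of $r_\Pi\otimes r_\Pi^\gamma$ \cite[Theorem 1.3]{SS}.

Let $U$ be $K_0(\operatorname{cond}\pi_w)$ above $\Sigma$ and hyperspecial for the unitary group elsewhere. Take coefficients of the weight of $\pi$ and localize at $\bar r$. Some fixed prime is decomposed generic for all large $\ell$. So by \cite[Theorem 6.3.1]{CS} and \cite{Ko} the localized cohomology is torsion free and lies in the middle degree, at all the levels below. For large $\ell$ no other eigensystem of level $U$ is congruent to $\pi$. Hence at level $U$ we get a lattice $H_0$ of rank $n^2$.

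\emph{Taylor--Wiles level.} Let $\Delta_N$ be the $\ell$-part of the product of the multiplicative groups of the residue fields at the $w_{q,N}$. At these places use the parahoric of type $(n-1,1)$, mapped to $\Delta_N$ by $g\mapsto g_{nn}\,\mathrm{sim}(g)^{-1/2}$. Pass to the kernel, and localize the operators $U_q$ at the chosen eigenvalues. As in \cite[\S3.2]{CHT}, the resulting module $H_N$ is free over $\Lambda_N=\cO[\Delta_N]$ with coinvariants $H_0$.

Every $\Pi$ occurring in $H_N$ is cuspidal. Suppose not. Each of its cuspidal constituents, after a fixed twist, descends to a definite unitary group of smaller rank. Its eigensystem mod $\ell$ occurs at parahoric level at the $w_{q,N}$. There it lifts to a form unramified at these places, because their norms are $\equiv1$ and their Frobenius eigenvalues are distinct. So $\pi$ is congruent to a non-cuspidal isobaric representation from a finite set independent of $\ell$. For large $\ell$ this contradicts the theorem of Jacquet and Shalika.

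Each character of $\Delta_N$ therefore accounts for exactly one $\Pi$, and the Hecke algebra of $H_N$ is $\Lambda_N$. The twisting character is also $\Lambda_N$-valued, since elements of unit trace generate $\Gal_F$ by Lemma~\ref{envelope}(iii). Untwist and patch. This gives $E$, $H$ and (i).

\emph{Duality.} Diagonalize the hermitian form, and let $g\mapsto\bar g$ be entrywise conjugation. Conjugating the action of $F$ and the level structure in the moduli problem identifies the conjugate of $X_U$ under $c$ with $X_{\bar U}$, and dualizes the coefficients up to a Tate twist. At split places $\bar g^{-1}$ is the transpose of $g$, for $g$ unitary. Each of our levels is conjugate to its image under $g\mapsto\bar g$, by Atkin--Lehner elements above $\Sigma$ and at the $w_{q,N}$. This conjugation carries the adjoints of $\Delta_N$ and $U_q$ back to themselves. Poincar\'e duality thus gives a perfect $\Lambda_N$-bilinear pairing as in (ii), up to a character. That character is a self-twist of $\tr_H$, so it is trivial by Lemma~\ref{envelope}(iii).

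\emph{Monodromy.} For large $\ell$, the lattice $H_0$ is a direct summand of the localized cohomology at a neat level that is Iwahori at $w$ and $\gamma w$. Indeed, fixed Hecke operators in the two directions have a composite acting by a nonzero algebraic number.

By \cite{Ca}, the integral model at that level is \'etale locally a product of two semistable schemes. The graded pieces of the monodromy filtration on nearby cycles are sums of twisted constant sheaves on smooth projective strata, and the $j$th power of monodromy identifies the pieces $j$ and $-j$. This holds with $\cO$-coefficients once $\ell>2n$, by the semistable case, the K\"unneth formula and the Clebsch--Gordan rule. The $\pi$-part of the rational cohomology of each stratum lies in its middle degree \cite[Proposition 5.10]{Ca}.

Apply \cite{Ga} and \cite{KM} to the Kuga--Sato varieties over the strata. For large $\ell$ their cohomology is torsion free, and the Hecke eigensystems in each degree do not depend on $\ell$. So the localized weight spectral sequence degenerates integrally, and monodromy identifies $\mathrm{gr}_jH_0$ with $\mathrm{gr}_{-j}H_0$. For large $\ell$, an equivariant map $H_0/\varpi\to(H_0/\varpi)(1)$ raises Frobenius weights by $2$ and commutes with monodromy. By Clebsch--Gordan it is zero. Local duality and Nakayama's lemma give (iii).
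\end{proof}

We replace $E$ by its image in $\fh_{(0)}$. The constituents at the generic point are called \emph{blocks}.

\begin{lem}\label{semisimple}
Every prime $\fp\subset S$ of height at most $3$ is good. If $\fp$ has height one and $y,y'$ lie in the radical of $E_\fp$, then $\tr(yy')\in\fp^2S_\fp$.
\end{lem}

\begin{proof}
Let $\Omega'$ be the kernel of $g\mapsto g^\gamma\in E^\times$. It contains every $\iota_q$. At most three $s_q$ lie in $\fp$. So for each constituent $\sigma_a$ at $\fp$, some $\iota_q$ is a nontrivial pseudo-reflection on $\sigma_a$ and is trivial on the other constituents.

The representation $\sigma_a$ is not induced. Otherwise its trace would vanish on a coset of a subgroup of index at most $n!$, contrary to Lemma~\ref{envelope}(iii). By Clifford theory, the $\sigma_a$ are absolutely irreducible and distinct on $\Omega'$. Hence the constituents $\sigma_a\otimes\sigma_b^\gamma$ of $H\otimes\kappa$ are irreducible and distinct. Each is self-dual by Proposition~\ref{dim}(i). So the pairing splits off every irreducible submodule, and $H\otimes\kappa$ is semisimple. Now $\End(\bigoplus\sigma_a)$ is a direct summand of $\End(H\otimes\kappa)$, and $\fp$ is good by Proposition~\ref{shimura}(iii).

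Let $\fp$ have height one, and complete at $\fp$. By Lemma~\ref{normal}, $y$ and $y'$ are images of elements of the group ring of $\Omega'$. These elements kill the semisimple module $H\otimes\kappa$. Since $\tr_H=n\tr$ on $\Omega'$, we get $n\tr(yy')\in\fp^2$.
\end{proof}

\begin{prop}\label{rigid}
The reflexive hull of $E$ is $\fg=\prod_j\End_S(L_j)$, where the $L_j$ are free modules, one for each block, with perfect symmetric forms inducing $*$. Moreover:
\begin{enumerate}
\item[(i)] for every finitely generated $S$-module $W$, a class in $H^1(\fg\otimes W)$ with zero residues is zero;
\item[(ii)] if all constituents at a prime $\fp$ are self-dual, then each $L_j\otimes\kappa$ is absolutely irreducible.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fp$ have height one and uniformizer $t$. By Proposition~\ref{dim}, $E\otimes\kappa$ has at most one edge. Suppose it has one, $\fm_{ab}$. Then $E_\fp$ has a basis of matrix units with structure constants $0$, $1$ and $t^e$, and $e\ge2$ by Lemma~\ref{semisimple}. So every derivation $S\to\kappa$ extends to a derivation $E_\fp\to E\otimes\kappa$. The derivations $\partial/\partial s_q$ give $m$ classes with independent residues, so $H^1(E\otimes\kappa)\to H^1(\fh_\fp)$ is onto. Also $H^2(E\otimes\kappa)=0$, by Proposition~\ref{unobs} and Lemma~\ref{semisimple}. Hence $H^2(\fm_{ab})=0$. This contradicts $h^2(\fm_{ab})=h^1(\fm_{ab})\ge1$.

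So $E_\fp$ is a product of matrix algebras. Since $S$ is factorial, the reflexive hull has the stated form. The forms are symmetric by Proposition~\ref{dim}(i) at the generic point.

The Selmer complex of $\fg$ is perfect, and its formation commutes with derived tensor products. The $\partial/\partial s_q$ give a map to it from $S^m[-1]$, which is split on $H^1$ by the residues. The cone $C$ has amplitude $[0,2]$ and Euler characteristic $0$. It is acyclic at primes of height at most $1$, where $\fg\otimes\kappa=\fh_\fp$. At a prime of height $2$, each $L_j\otimes\kappa$ is semisimple, being self-dual with distinct self-dual constituents. So $H^0(\fg\otimes\kappa)=0$, and $C_\fp$ is given by a square matrix. Its determinant is a unit in codimension one, hence a unit. A perfect complex of amplitude $[0,2]$ over a regular ring that is acyclic in codimension at most $2$ is acyclic. This proves (i).

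In (ii), $L_j\otimes\kappa$ is again semisimple. Suppose it is reducible, and use a basis adapted to the $e_i$. Let $e\ge1$ be maximal such that all entries of $E$ joining different constituents of $L_j\otimes\kappa$ lie in $\fp^eS_\fp$. Reducing these entries modulo $\fp^{e+1}$ gives a non-inner derivation with values in some $\fm_{ab}$. Its class has zero residues, contrary to (i).
\end{proof}

\subsection*{Adding a character}
Fix $\theta=\theta_i$, and let $S'=S[[s_q:q\in Q_\theta]]$. By class field theory, $\theta$ has a polarized deformation $L_0$ over $S'$ with inertia as in (c). Extend the $L_j$ to $S'$, and regard $L_0$ as one more block. This gives a family for $\bar r\oplus\bar\theta$. Since $\theta$ is ramified above $\Sigma$, every prime of $S'$ of height at most $3$ is good. By Proposition~\ref{rigid}(ii), its constituents are the $L_j\otimes\kappa$.

\begin{prop}\label{cross}
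For distinct $a,b\ge0$, put $\fm=\Hom(L_a,L_b)\oplus\Hom(L_b,L_a)$. Then $H^1(\fm\otimes k)=0$.
\end{prop}

\begin{proof}
The Selmer complex of $\fm$ is given by a square matrix. Suppose that its determinant $A$ is not a unit.

\emph{Step 1: three points.} Let $P_j$ be the characteristic polynomial of $\phi$ on $L_j$, and let $B$ be the resultant of $P_a(X)$ and $P_b(N_0X)$. It is not a unit, because $\phi$ is residually trivial. Choose primes $\bar x\supset x\supset y$ of $S'$, minimal over $(\varpi,A,B)$, $(A,B)$ and $(B)$ respectively.

At $\bar x$ and at $x$ we have $\codim\le2$, $\delta\ge1$ and $h^1(\fm)\ge1$. By Proposition~\ref{dim}(iii), equality holds in all three, and $H^1$ vanishes for every other pair of blocks. So $x$ has height $2$ and characteristic $0$. At $\bar x$ the only coincidence among the eigenvalues of $\phi$ is one double eigenvalue, shared by $L_a$ and $L_b$. At $x$ the eigenvalues are distinct, and exactly one pair has ratio $N_0$. Proposition~\ref{dim}(iv) then gives $\tilde H^1=H^1$ at $x$ for all pairs of blocks.

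Put $\Phi=\prod_{i\ne j}(\alpha_i-N_0\alpha_j)$, where the $\alpha_i$ are the $n+1$ eigenvalues of $\phi$. This makes sense in any family. It has a simple zero at $y$. Indeed, only one factor vanishes there, and derivations of $S'$ span $H^1(\fh_y)$, which surjects onto $H^1_{\mathrm{ur}}(F_{w_0},\fh_y)$.

\emph{Step 2: automorphic forms.} Consider the definite unitary group of the form $\sum_{i=0}^n x_i\bar x_i$. To normalize, twist throughout by a fixed character $\eta$ with $\eta\eta^c=\epsilon^{-1}$, unramified outside $\Sigma$. Let $\Pi$ be cuspidal and conjugate self-dual with the weights of $\pi$, and let $\theta'$ have the weights and polarization of $\theta$. Assume both are unramified at inert places. Then $\Pi\boxplus\theta'$ descends to a unique automorphic representation that is spherical at the inert places, with multiplicity one. This is the multiplicity formula \cite[Theorem 1.7.1]{KMSW}, which in this case follows from \cite[Theorem 5.1]{Lab} and \cite{CHL}. The obstruction is a product of signs over the real places, and places exchanged by $\gamma$ contribute equally.

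Take the newvector level of $\pi\boxplus\theta$ above $\Sigma$, localize, and patch along $Q\cup Q_\theta$. For large $\ell$ the module has rank one before the Taylor--Wiles primes are added. So at hyperspecial level at $q_0$ the patched module is $S'f$ for a single vector $f$. Its eigenvalues are those of $\bigoplus_{j\ge0}L_j$, because the corresponding forms $\Pi\boxplus\theta'$ occur for every character of the diamond group.

Let $\mathcal M$ be the patched module for the parahoric of type $(n,1)$ at $w_0$. Let $\mathcal M_\chi$ be its analogue for a character $\chi$ of order $\ell$ of the $\GL_1$ factor. Both are finite free over $S'$, and $\mathcal M/\varpi=\mathcal M_\chi/\varpi$. Let $\T$ be the patched Hecke algebra of their sum. The support of $\mathcal M$ contains the \emph{old component} $\operatorname{Spec}S'$, and we regard $\bar x,x,y$ as points of it. By local-global compatibility:
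\begin{itemize}
\item on $\mathcal M$ the element $\iota_0$ is unipotent, and each classical eigenform is spherical at $w_0$ or has $\Phi=0$;
\item on $\mathcal M_\chi$ we have $\iota_0=1+(\zeta-1)p$, with $p$ an idempotent of rank one and $\zeta$ a primitive $\ell$th root of unity \cite[\S3.1]{CHT}.
\end{itemize}

As in Proposition~\ref{shimura}, conjugation and Atkin--Lehner elements give a perfect $S'$-bilinear form on $\mathcal M$ for which $\T$ and $U=U_{w_0}$ are self-adjoint. By Macdonald's formula for spherical functions,
\[
\langle U^if,U^jf\rangle=\text{unit}\cdot\sum_s\alpha_s^{i+j+1}\prod_{t\ne s}\frac{\alpha_s-N_0^{-1}\alpha_t}{\alpha_s-\alpha_t},
\]
after normalizing $U$. So the Gram determinant $G$ of $f,Uf,\dots,U^nf$ is a unit times $\Phi$. At finite level, and hence in the limit, $G^2\Phi\mathcal M$ lies in the span of these vectors. Thus $\Phi=0$ on every component of the support other than the old one.

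Some such component $Y$ passes through $y$. Otherwise, after completing at $y$, the vectors $U^if$ would span a sublattice of finite colength in a unimodular lattice. Then $G$ would vanish to even order at $y$, contrary to Step 1.

Every point used below specializes to $\bar x$ and has codimension at most $2$. By semicontinuity it is good as soon as it is unramified at $q_0$. Call a point \emph{linked} if one of its constituents involves both $L_a$ and $L_b$. No point of the old component is linked. For a point $Z$, let $E_Z$ be the image of the family in $\fh_Z$. If $Z$ is linked and a specialization $Z'$ is not, then $E_Z$ has an edge at $Z'$, by Nakayama's lemma.

\emph{Step 3: an unramified linked point.} The generic point of $Y$ is ramified at $q_0$. Otherwise $\Phi=0$ would give $\delta\ge1$ in codimension $0$. So $\log\iota_0\ne0$ on $Y$. It maps one of the two distinguished eigenlines of $\phi$ to the other, so $Y$ is linked.

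By Step 1, $E_Y$ has a single edge at $x$, namely $\fm$, and its class is unramified. Hence for $e_i$ in $L_a$ and $e_j$ in $L_b$, the modules $e_iE_Ye_j$ and $e_jE_Ye_i$ are free of rank one at $x$. After adjoining the eigenvalues of $\phi$, we can write $\log\iota_0$ as a function $\beta$ times a generator, with $\beta(x)=0$.

Let $W$ be a component of $\beta=0$ through $x$. It has codimension $1$, and $E_Y$ is unramified there. As $\delta(W)\ge1$, Proposition~\ref{dim} shows that $E_Y$ has no edge at $W$. So $W$ is linked. Let $\bar W$ be a component of $W\cap\{\varpi=0\}$ through $\bar x$. It also has codimension $1$ and $\delta\ge1$. The same argument, applied to $E_W$, shows that $\bar W$ is linked and that $\delta(\bar W)=1$. The double eigenvalue of $\phi$ now lies in a single constituent, and $\dim\fh_{\bar W}^\phi=n+1$. So the minimal polynomial of $\phi$ at $\bar W$ has degree $n+1$.

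\emph{Step 4: lowering the level.} Since $\bar W$ has characteristic $\ell$, it lies on a component $Z$ of the support of $\mathcal M_\chi$. On $Z$, the element $\phi$ commutes with $p$, and $\phi p=\alpha p$ for some $\alpha$ integral over $Z$. Adjoin $\alpha$, and write the characteristic polynomial of $\phi$ as $(X-\alpha)P(X)$. Then $P(\phi)=P(\alpha)p$.

As $P$ has degree $n$, we have $P(\phi)\ne0$ at $\bar W$. Choose $e\in E_Z$ with $\tr(eP(\phi))$ a unit at a point above $\bar W$. Then
\[
\iota_0-1=\mu P(\phi),\qquad\text{where}\quad\mu=\frac{\zeta-1}{P(\alpha)}=\frac{\tr(e(\iota_0-1))}{\tr(eP(\phi))}.
\]
The function $\mu$ is regular at that point and vanishes there. Let $V$ be a component of $\mu=0$ through it. As $\zeta-1=\mu P(\alpha)$, it has characteristic $\ell$, and so codimension $0$. It is unramified at $q_0$. By Proposition~\ref{dim}(iii), $\delta(V)=0$, so $\Phi\ne0$ on $V$. But $V$ lies in the support of $\mathcal M_\chi/\varpi=\mathcal M/\varpi$. So $V$, and with it $\bar W$, lies on the old component. This is impossible, since $\bar W$ is linked.
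\end{proof}

\begin{proof}[Proof of Theorem~\ref{irred}]
Put $\bar L=\bigoplus_{j\ge1}L_j\otimes k$. It carries a perfect symmetric form, and its semisimplification is $\bar r$. We claim that every irreducible submodule $\sigma\subset\bar L$ is self-dual. Suppose not. Then $\sigma\subset\sigma^\perp$. Let $n_\sigma$ be its dimension and $J_\tau$ its weights. Sums over $\tau$ run over the $2d$ embeddings of $F$.

For each $i$, the module $V=\Hom(\bar\theta_i,\sigma)\oplus\Hom(\bar L/\sigma^\perp,\bar\theta_i)$ embeds in a sum of the modules of Proposition~\ref{cross}, and the quotient has no invariants. So $h^1(V)=0$ and $\chi(V)\le0$. By \eqref{euler} this says
\begin{equation}\label{gap}
\sum_\tau\sum_{u\in J_\tau}\sgn(u-t_{\tau,i})\ge0 .
\end{equation}

Next, let $\fu_1\subset\End\bar L$ be the nilradical of the stabilizer of $\sigma\subset\sigma^\perp$, and let $\fu_2=\Hom(\bar L/\sigma^\perp,\sigma)$. By Propositions~\ref{rigid}(i) and~\ref{cross}, a class in $H^1(\End\bar L)$ with zero residues vanishes. Classes coming from $\fu_i$ have zero residues. Hence
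\[
\chi(\fu_i)\le h^1(\fu_i)\le h^0(\End\bar L/\fu_i)\le n .
\]
The form is symmetric, so $\dim\fu_2^{c_v}=n_\sigma(n_\sigma-1)/2$. Formula \eqref{euler} gives
\[
\chi(\fu_1)+\chi(\fu_2)=dn_\sigma-\frac12\sum_\tau\sum_{u\in J_\tau}\sum_{u'\in H_\tau}\sgn(u-u').
\]
As $d>2n$, we obtain
\begin{equation}\label{nogap}
\sum_\tau\sum_{u\in J_\tau}\sum_{u'\in H_\tau}\sgn(u-u')>0 .
\end{equation}

Add \eqref{nogap} to the inequalities \eqref{gap} for all $i$. The set $H_\tau$ and the $t_{\tau,i}$ together make up $I$, and $\sum_{t\in I}\sgn(u-t)=2u-n+1$. So $\sum_\tau\sum_{u\in J_\tau}(2u-n+1)>0$. This contradicts Lemma~\ref{envelope}(iv) and proves the claim.

Every irreducible submodule of $\bar L$ is therefore nondegenerate and splits off. So $\bar L$ is semisimple with self-dual constituents. By Proposition~\ref{rigid}(ii), each $L_j\otimes k$ is absolutely irreducible. Setting all $s_q=0$ writes $r$ as a sum of odd polarized Fontaine--Laffaille representations, one for each block. By Lemma~\ref{envelope}(iii) their reductions are irreducible on $\Gal_{F(\zeta_\ell)}$. By (B) each lies in a compatible system. By (A) some member of our system is irreducible, so there is only one block.
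\end{proof}

\subsection*{Root systems}
It remains to compare monodromy groups at different primes.

\begin{lem}\label{lift}
Let $P\colon\Gal_F\to\mathrm{PGL}_s(\bar\Q_\ell)$ be finitely ramified, and crystalline above $\ell$ with distinct Hodge--Tate weights. Assume $\ell$ is unramified in $F$ and large compared with $s$ and the weights. Suppose that $P$ is residually irreducible on $\Gal_{F(\zeta_\ell)}$, and that for every complex conjugation $c$, a symmetric form identifies $P^c$ with $P^\vee$. Then $P$ lifts to a member of a pure, regular, totally odd polarizable system.
\end{lem}

\begin{proof}
We follow \cite[\S3.2]{Pa}. By Tate's theorem there is a finitely ramified lift with determinant of finite order. Locally above $\ell$ it is a twist of a Fontaine--Laffaille representation. Its Sen weights at $\tau$ lie in $k_\tau+\Z$ with $k_\tau\in\Q$, and by duality we can take $k_{\tau c}=-k_\tau$. Some $\ell$-adic character has Sen weights $k_\tau$, namely a root of an algebraic Hecke character, up to finite order. Twisting by its inverse gives a geometric, potentially diagonalizable lift. The symmetric forms make it totally odd polarized, and (B) applies.
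\end{proof}

By Serre's theory of Frobenius tori (see \cite{LP1}), there is a place $v$ whose Frobenius eigenvalues define a $\Q$-torus $\mathbf T$ that is a maximal torus of $\bG_\ell$ for all large $\ell$. Each embedding $\bar\Q\to\bar\Q_\ell$ then determines a root system inside $X^*(\mathbf T)$.

\begin{prop}\label{roots}
For an admissible system and large $\ell$, this root system depends neither on $\ell$ nor on the embedding.
\end{prop}

\begin{proof}
The root system of a direct sum is the union of those of the summands. So by Lemma~\ref{reduce} it suffices to compare the members $r=r_\lambda$ of a connected cuspidal system. We use induction on $n$. For large $\ell$, the derived monodromy group of $r$ is irreducible by Theorem~\ref{irred}, and its weights have multiplicity one.

Suppose that for some large $\lambda$ this group is not almost simple. Then $r$ is projectively a tensor product $P_1\otimes P_2$. Complex conjugations preserve each simple factor, and by Lemma~\ref{odd} the resulting forms on the $P_i$ are symmetric. So Lemma~\ref{lift} applies to each $P_i$. At every place, $r$ is then projectively the tensor product of the members of two smaller systems. Its root system is the union of theirs, and the induction hypothesis applies.

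Otherwise the group is almost simple for all large $\lambda$. The multiplicity free irreducible representations of almost simple groups are as follows \cite[Theorem 4.6.3]{Ho}: symmetric and exterior powers in type A, the standard, spin and half-spin representations, the $14$-dimensional representation of $\mathrm{Sp}_6$, and the smallest representations of $G_2$, $E_6$ and $E_7$. By inspection, the weights determine the roots, with one exception: the standard representations of $\mathrm{Sp}_n$ and $\mathrm{SO}_n$ have the same weights.

So suppose $r_\lambda$ is symplectic and $r_{\lambda'}$ is orthogonal, up to scalars. By Lemma~\ref{odd}, both projective representations extend to $\Gal_{F^+}$, preserving their forms up to scalars. In each case write $\End=\mathfrak s\oplus\mathfrak s'$, where $\mathfrak s$ is the Lie algebra of the form. As a $\Gal_{F^+}$-module, $\ad r=\mathfrak s\oplus(\mathfrak s'\otimes\delta_{F/F^+})$, with $\delta_{F/F^+}$ the quadratic character.

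Choose another CM quadratic extension $F'/F^+$, unramified at $\ell$. By Lemma~\ref{lift}, the projective representation at $\lambda$, restricted to $\Gal_{F'}$, lifts to a compatible system. Its member at $\lambda'$ lifts the other projective representation. This is because it does so on $\Gal_{FF'}$, whose image has trivial centralizer.

Let $v$ be split in $F'$ and inert in $F$. The traces of $\Frob_v$ on $\mathrm{Sym}^2$ and on $\wedge^2$, divided by the multiplier, agree at $\lambda$ and $\lambda'$. So $\tr\mathfrak s-\tr\mathfrak s'$ takes opposite values at $\lambda$ and $\lambda'$. But it is the trace on $\ad r$, which equals $-\epsilon(\Frob_v)^{n-1}\tr r(\Frob_v^2)$ and does not depend on the place. So it vanishes for a set of $v$ of positive density. This is impossible, since the projective monodromy group at $\lambda$ is the connected group $\mathrm{PGSp}_n$.
\end{proof}

We can now finish.

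\begin{proof}[Proof of Theorem~\ref{main}]
For (ii) we may replace $K$ by a finite extension, since this only shrinks the compact group $\Gamma_\ell^{\scn}$. By Lemma~\ref{reduce}, Theorem~\ref{irred} and Lemma~\ref{envelope}(iii), we may assume that $\bG_\ell$ is connected and that $\rho_\ell\otimes\bar\Q_\ell$ is a sum of residually irreducible representations.

As in the proof of \cite[Theorem 7]{HL1}, $\Gamma_\ell^{\scn}$ lies in $\mathcal G(\cO')$, where $\mathcal G$ is a split semisimple model of $\bG_\ell^{\scn}$ over the integers $\cO'$ of an extension of bounded degree. Let $\mathbf H\subset\mathcal G_{\bar\F_\ell}$ be generated by the one-parameter groups through the unipotent elements in the reduction of $\Gamma_\ell^{\scn}$. On $\bar\rho_\ell$ it acts through the derived group of the algebraic envelope. So it is irreducible on each summand, and by \cite{Hu1} its semisimple rank is that of $\mathcal G$.

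By the Borel--Tits theorem $\mathbf H$ is semisimple. If it were proper, the theorem of Borel and de Siebenthal would give an element of its center that is not central in $\mathcal G$. By Schur's lemma that element would be scalar on every summand, which is absurd. So the envelope has the same root system as $\bG_\ell$. In the language of \cite{HL1}, the $\ell$-dimension of $\Gamma_\ell^{\scn}$ and its $\ell$-ranks of all types are those of $\bG_\ell^{\scn}$.

Now $\Gamma_\ell^{\scn}\subset\mathcal H(\Z_\ell)$ for some parahoric model $\mathcal H$. By \cite[Theorem 4(iv)]{HL1}, the special fiber of $\mathcal H$ is semisimple, so $\mathcal H(\Z_\ell)$ is hyperspecial. By \cite[Theorem 4(iii)]{HL1}, $\Gamma_\ell^{\scn}$ surjects onto $\mathcal H(\F_\ell)$. By \cite{Va}, it equals $\mathcal H(\Z_\ell)$. This proves (ii), and shows that $\bG_\ell^\circ$ is quasi-split.

By Proposition~\ref{roots}, the common root system in $X^*(\mathbf T)$ is stable under $\Gal_\Q$. The coroots are determined by the roots and by the invariant form given by the weights of $\rho_\ell$. We thus have a root datum with an action of $\Gal_\Q$, which defines a quasi-split group $\bG$ over $\Q$. For large $\ell$, the groups $\bG\times_\Q\Q_\ell$ and $\bG_\ell^\circ$ are quasi-split with the same root datum and the same outer Galois action. So they are isomorphic.
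\end{proof}

\section{Applications and Extensions}

\begin{cor}\label{variety}
Let $X$ be a smooth projective variety over a totally real field, with $h^{p,q}(X)\le1$ whenever $p+q=i$. Then Larsen's conjecture holds for $H^i(\bar X,\Q_\ell)$. The reductive quotients of the connected monodromy groups come from one group over $\Q$ for all large $\ell$.
\end{cor}

\begin{proof}
The semisimplified system is pure and regular. It is totally odd polarized by the Lefschetz pairing, which has sign $(-1)^i$ and multiplier $\epsilon^{-i}$. Semisimplification does not change $\Gamma_\ell^{\scn}$.
\end{proof}

This covers, for example, $H^3$ of every Calabi--Yau threefold with $h^{2,1}=1$ over a totally real field.

\begin{cor}\label{adelic}
Let $\cR$ be admissible. There is an $\ell_0$ such that the image of $\Gal_K$ in $\prod_\ell\Gamma_\ell$ contains $\prod_{\ell>\ell_0}\Delta_\ell$, where $\Delta_\ell$ is the image of the hyperspecial group $\Gamma_\ell^{\scn}$ in $\bG_\ell(\Q_\ell)$.
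\end{cor}

\begin{proof}
For large $\ell$ the group $\Gamma_\ell^{\scn}$ is perfect, so $\Delta_\ell\subset\Gamma_\ell$. Its finite simple quotients are of Lie type in characteristic $\ell$. By \cite{LP2}, no such group is a subquotient of $\Gamma_{\ell'}$ for $\ell'\ne\ell$, once $\ell$ is large compared with the dimension. By Goursat's lemma the adelic image contains $\Delta_\ell$, placed in the $\ell$th factor. The adelic image is closed, so it contains the product.
\end{proof}

The next statement contains the theorem of \cite{HL1}. It imposes no condition on the base field, the Hodge numbers or self-duality.

\begin{cor}\label{mixed}
Let $X$ be a smooth projective variety over any number field $K'$. Let $\bG_\ell$ and $\Gamma_\ell$ be attached to a compatible subsystem of $H^i(\bar X,\Q_\ell)$. Let $\cR$ be an admissible system over a subfield of $\bar K'$. The following holds for all large $\ell$. Suppose that each simple factor of the adjoint group of $\bG_\ell^{\scn}$ is either of type A, or a quotient of the connected monodromy group of $\cR$, compatibly with the action of an open subgroup of $\Gal_{K'}$. Then $\Gamma_\ell^{\scn}$ is hyperspecial.
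\end{cor}

\begin{proof}
After a fixed finite extension, the joint monodromy group of the two systems is connected, and the compatibility holds on the whole Galois group. Write $\bG_\ell^{\scn}=\bG_1\times\bG_2$, where $\bG_2$ collects the factors coming from $\cR$. By Theorem~\ref{main}, the projection of $\Gamma_\ell^{\scn}$ to $\bG_2$ is hyperspecial.

The total $\ell$-rank of $\Gamma_\ell^{\scn}$ is the rank of $\bG_\ell^{\scn}$ \cite{Hu1,HL1}, and $\ell$-rank is additive. So the kernel of the projection has $\ell$-rank equal to the rank of $\bG_1$. As $\bG_1$ is of type A, this kernel is hyperspecial in $\bG_1(\Q_\ell)$ by \cite[Theorem 7]{HL1}. It is then maximal compact, so it equals the projection of $\Gamma_\ell^{\scn}$ to $\bG_1$. Hence $\Gamma_\ell^{\scn}$ is the product of the two hyperspecial groups.
\end{proof}

\begin{remark}
Larsen's conjecture for an arbitrary variety remains open. Our method deforms the representation through automorphic forms on unitary groups. It therefore says nothing about a simple factor outside type A that does not come from a regular polarizable system. We also give no explicit bound for the exceptional primes.
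\end{remark}

\end{document}
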